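\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\bits}{\mathrm{bits}}
\newcommand{\head}[1]{\vskip.12in\noindent{\bf #1}\ }
\begin{document}

\begin{center}
{\Large\bf The Quadratic Threshold for Sparse Principal Component Analysis
from Lattice Cryptography}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In the spiked covariance model with $n$ observations, dimension $N$ and spike
$\lambda\le1$, an eigenvector with $k$ significant coordinates can be estimated
consistently once $n\lambda^2\gg k\log N$. Known polynomial-time estimators need
$n\lambda^2$ of order $k^2$. Existing reductions explain this gap by the planted
clique conjecture, which is itself a statement about a hidden sparse
eigenvector. We derive the gap from a hypothesis that involves no hidden
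support: the secret key of an explicit homomorphic encryption scheme cannot be
recovered from its public key. The scheme is built from module and sparse
learning with errors and, like bootstrapped schemes, contains a key cycle. Under
this hypothesis, if $(\log n)^2\le k\le\exp((\log n)^{1/30})$ and
$n\lambda^2\le k^2/(8\log n)$, every polynomial-time estimator has
asymptotically the largest possible risk over an $l^q$ ball. In this range the
sufficient condition of Paul and Johnstone is therefore necessary up to
logarithmic factors. The main step is an unconditional reduction that turns a
public key into a planted clique instance, with a clique larger than every power
of the logarithm of the number of vertices.
\end{abstract}

\section{Introduction}

Sparsity is the usual remedy for the inconsistency of principal component
analysis (PCA) in high dimensions (Johnstone and Lu (2009)). Suppose that $n$
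Gaussian observations in $\mathbb{R}^N$ have covariance
$I+\lambda\theta\theta^T$, where $\lambda\le1$ and $\theta$ has $k\le\sqrt N$
significant coordinates. Paul and Johnstone (2012) obtained minimax lower bounds
for estimating $\theta$, and showed that their augmented sparse PCA (ASPCA)
attains them in a sparse regime. Their estimator needs a consistent first stage,
and hence the condition
\begin{equation}\label{eq:quad}
n\lambda^2\gg k^2\log N .
\end{equation}
They conjectured that the minimax rate remains the same under the weaker
condition
\begin{equation}\label{eq:lin}
n\lambda^2\gg k\log N .
\end{equation}
This is true (Vu and Lei (2013), Cai, Ma and Wu (2013)), but the estimators that
show it search over supports. Polynomial-time methods have improved
(\ref{eq:quad}) only in the logarithm (Deshpande and Montanari (2016)). Whether
the square is unavoidable has become the central question of the subject. Three
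lines of work bear on it.

\begin{itemize}
\item \textit{Restricted algorithms :} Low-degree polynomials fail below the
quadratic threshold (Ding, Kunisky, Wein and Bandeira (2024)). In related spiked
models their optimal risk is now known exactly (Fu, Jones, Sohn and Wein
(2026)). These results do not concern general polynomial-time estimators.

\item \textit{Reductions from planted clique :} Berthet and Rigollet (2013) and
Wang, Berthet and Samworth (2016) derived the threshold from the hardness of the
planted clique problem. Gao, Ma and Zhou (2017), Brennan, Bresler and Huleihel
(2018) and Brennan and Bresler (2019) did so in the Gaussian spiked model.
Bresler and Harbuzova (2025) proved an equivalence with the spiked Wigner model
in a range of parameters. A planted clique is, however, a sparse rank-one
perturbation of a random matrix. These results transfer hardness between
versions of one problem.

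\item \textit{Reductions from cryptography :} The learning with errors (LWE)
assumption of Regev (2009) implies hardness of learning Gaussian mixtures
(Bruna, Regev, Song and Tang (2021), Gupte, Vafa and Vaikuntanathan (2022)). The
hard distributions there match many moments of the Gaussian law, whereas the
signal in PCA lies in the second moment. Work connecting planted clique with
cryptography has mostly gone the other way, building schemes from its hardness
(Juels and Peinado (2000), Abram \textit{et al.} (2023), Ghosal, Hair, Jain and
Sahai (2026)).
\end{itemize}

The aim of this paper is to derive the quadratic threshold from a cryptographic
hypothesis. Theorem 1 shows that an estimator which improves on (\ref{eq:quad})
by a factor of order $(\log n)^2$ would recover the secret key of a
lattice-based encryption scheme. Theorem 2 is the unconditional reduction behind
it. It converts a public key into a random graph on $m$ vertices with a planted
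clique of size up to $\exp((\log m)^{1/30})$. We know of no earlier derivation
of the exponent $2$, against all polynomial-time estimators, from a hypothesis
that does not itself posit a hidden sparse set.

The idea is to build the graph one vertex at a time. Each vertex carries a guess
for a short piece of the secret key and a guess for a short decryption hint. The
rare vertices whose guesses are correct will form the clique. The reduction does
not know which they are, but a computation on the encrypted key does, and it
arranges for the edges between them to be present. This requires a ciphertext
with very many message bits, each readable from a short piece of the key and one
short common hint. We obtain one by multiplying a module LWE sample by a public
sparse matrix.

The result has two limitations. First, the hypothesis is a circular security
assumption. Assumptions of this type are standard in fully homomorphic
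encryption, but this instance is new, and we deduce it from the underlying LWE
problems only when the key cycle is cut. Second, the result covers
$k=n^{o(1)}$, where the critical spike tends to zero. It says nothing about
$k=n^{\Omega(1)}$, and so does not prove the planted clique conjecture in its
full range.

\section{Model}

We observe $X_1,\ldots,X_n$, independent with law
$N(0,I_N+\lambda\theta\theta^T)$, where $\lambda>0$ and $\|\theta\|=1$. All
parameters may depend on $n$.

\subsection{Loss and parameter space}

As in Paul and Johnstone (2012), the loss of a unit vector $\widehat\theta$ and
the parameter space are
\[
L(\widehat\theta,\theta)=2(1-|\langle\widehat\theta,\theta\rangle|),\qquad
\Theta_q(C)=\Big\{\theta\in\mathbb{S}^{N-1}:\sum_i|\theta_i|^q\le C^q\Big\},
\]
with $0<q<2$ fixed. The largest possible loss is $2$, which is the limiting risk
of a random guess. The effective sparsity is the integer $k$ defined by
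\[
k^{1-q/2}\le C^q<(k+1)^{1-q/2}.
\]
Thus $\Theta_q(C)$ contains $k^{-1/2}\mathbf{1}_S$ whenever $|S|=k$. Only these
vectors enter the lower bound, so it also holds for exactly $k$-sparse
eigenvectors.

\subsection{Known rates}\label{sec:known}

Suppose that $\lambda\le1$, $\log N\asymp\log n$ and $k\ge\log n$. By Cai, Ma
and Wu (2013), the minimax risk over $\Theta_q(C)$ is
$O((k\log N/(n\lambda^2))^{1-q/2})$. It therefore tends to zero under
(\ref{eq:lin}). With one spike, condition {\bf C3} of Paul and Johnstone (2012)
is equivalent to (\ref{eq:quad}). Their Theorem 3 then shows that the maximum
risk of ASPCA tends to zero.

\subsection{Computational conventions}

An algorithm is \textit{polynomial-time} if it is a sequence of randomized
Boolean circuits of polynomial size. An estimator reads the data rounded to
polynomially many digits. Two sequences of laws are \textit{close} if their
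total variation distance tends to zero.

We write $\mathrm{PC}(m,k)$ for the law of the following pair $({\cal G},S)$.
The set $S$ is a uniform $k$-subset of $m$ vertices. The graph ${\cal G}$
contains all edges inside $S$, and every other edge independently with
probability $1/2$. The law of the graph when $k=0$ is $G(m,1/2)$.

\section{A key recovery problem}\label{sec:key}

\subsection{Parameters}

Let $\kappa$ be a large integer. Put
\[
K=2^\kappa,\qquad c=\kappa^{18},\qquad d=K^4,\qquad Q=2^{K^3},\qquad
D=d\log_2Q=K^7 .
\]
Let $r$ be the power of two in $[\kappa^{28},2\kappa^{28})$. Fix a prime
$p\equiv1\pmod{2r}$ with $\kappa^{10}<\log_2p<\kappa^{10}+1$. Such a prime
exists for large $\kappa$ by the Siegel--Walfisz theorem. The exponents have not
been optimized. Let $\chi$ be the centered discrete Gaussian law on $\Z$ of
width $K^3$, conditioned on $[-K^4,K^4]$. The $u$-th coordinate vector is
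written $\delta_u$.

Let $R=\Z_p[X]/(X^r+1)$. The polynomial $X^r+1$ has distinct roots
$\zeta_1,\ldots,\zeta_r$ in $\Z_p$. The map
$e\mapsto\widehat e=(e(\zeta_i))_{i\le r}$ is a ring isomorphism from $R$ to
$\Z_p^r$. For $s\in R^c$, write $\widehat s_i\in\Z_p^c$ for its value at
$\zeta_i$. The value at $\zeta_i$ of the inner product $a\cdot s\in R$ is
$\langle\widehat a_i,\widehat s_i\rangle$.

Let $G=I_d\otimes(1,2,\ldots,Q/2)$, a $d\times D$ matrix. For $v\in\Z_Q^d$, let
$\bits(v)\in\{0,1\}^D$ be its binary expansion, so that $G\,\bits(v)=v$. On
matrices, $\bits$ acts column by column.

\subsection{The public key}

The secret key is a uniform $s\in R^c$. The public key has three parts. All
random choices below are independent.

\begin{itemize}
\item[(P1)] \textit{A sparse matrix.} For $u\le K$ and $l\le\kappa$, publish a
uniform index $i(u,l)\in\{1,\ldots,r\}$ and a uniform $\beta_{ul}\in\Z_p$. Let
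$B$ be the $K\times r$ matrix whose $u$-th row is
$\sum_l\beta_{ul}\delta_{i(u,l)}^T$.

\item[(P2)] \textit{An encryption of $s$ under a second key $t$.} This is the
scheme of Gentry, Sahai and Waters (2013). Draw
$\overline A\in\Z_Q^{(d-1)\times2D}$ and $\overline t\in\Z_Q^{d-1}$ uniformly,
and $\eta\sim\chi^{2D}$. Publish the matrix $A$ obtained by appending the row
$\overline t^T\overline A+\eta^T$ to $\overline A$. With $t=(-\overline t,1)$ we
have $t^TA=\eta^T$. For each binary digit $x$ of $(\widehat s_i)_{i\le r}$,
publish $AU+xG$, with a fresh uniform $U\in\{0,1\}^{2D\times D}$.

\item[(P3)] \textit{An encryption of $t$ under $s$.} Let $\tau\in[0,1)^D$ be
$G^Tt/Q$ reduced modulo $1$. For $u\le K$ and $j\le D$, publish a uniform
$a_{uj}\in R^c$ and
\begin{equation}\label{eq:switch}
y_{uj}=B\widehat\sigma_{uj}+f_{uj}+\lfloor p\tau_j\rfloor\delta_u\in\Z_p^K,
\qquad\sigma_{uj}=a_{uj}\cdot s+e_{uj}.
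\end{equation}
Here the $r$ coefficients of the polynomial $e_{uj}$ are drawn from $\chi$. The
$K$ entries of $f_{uj}$ are uniform on the integers in $[-p/K^{10},p/K^{10}]$.
\end{itemize}
The public key has length $K^{O(1)}$. A \textit{scrambled} key is obtained by
replacing all the $y_{uj}$ with independent uniform vectors.

\subsection{Hypotheses}

Call a sequence of randomized circuits \textit{feasible} if its size is
$2^{O(\kappa^{30})}$. The bounds for estimation use only the first of the
following hypotheses. The second is used for testing.
\begin{itemize}
\item[{\bf K1}] A feasible circuit that is given the public key outputs $s$ with
probability tending to zero.
\item[{\bf K2}] A feasible circuit distinguishes a public key from a scrambled
key with advantage tending to zero.
\end{itemize}

The scheme is assembled from three established problems. In the next statements,
``pseudorandom'' means that every feasible circuit has advantage
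$K^{-\omega(1)}$ in distinguishing the object from a uniform one.
\begin{itemize}
\item[{\bf E1}] \textit{Module LWE} (Langlois and Stehl\'e (2015)). Given the
$a_{uj}$, the family $(a_{uj}\cdot s+e_{uj})_{u,j}$ is pseudorandom.
\item[{\bf E2}] \textit{Sparse LWE} (Jain, Lin and Saha (2024)). Given (P1), the
vector $B\widehat\sigma+f_{11}$ is pseudorandom when $\sigma\in R$ is uniform.
\item[{\bf E3}] \textit{LWE} (Regev (2009)). The matrix $A$ is pseudorandom.
\end{itemize}

\head{Proposition 1:} \textit{Assume {\bf E1}--{\bf E3}. If (P2) encrypts any
fixed string in place of the digits of $\widehat s$, then parts (P2) and (P3)
are jointly pseudorandom given (P1).}

\head{Remark :} Thus {\bf K1} and {\bf K2} say that closing the cycle between
the two keys does not destroy security. The pair (P2), (P3) plays the role of
the bootstrapping key and key-switching key in schemes such as that of Ducas and
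Micciancio (2015), where the analogous assumption is made. It is not automatic:
Koppula and Waters (2016) built LWE-based schemes designed to have insecure
cycles. Note that the sparsity pattern of $B$ is public, and that $s$ and
$\overline t$ are uniform.

\head{Remark :} Lattice reduction attacks on LWE in dimension $n_0$, with
modulus $p_0$ and relative noise $\alpha$, are estimated to take time
$\exp(\Omega(n_0\log p_0/\log^2(1/\alpha)))$ (Albrecht, Player and Scott
(2015)). The exponent is $\kappa^{36}$ for {\bf E1} and {\bf E2}, and $K$ for
{\bf E3}, compared with the $\kappa^{30}$ that we need. Sparsity in {\bf E2}
produces no small subsystem to attack: by a union bound, with probability
tending to one, every set of $j\le r/4$ coordinates supports at most $j$ rows of
$B$. These estimates are evidence for the hypotheses and are not used in any
proof.

\section{Lower bounds on the risk}

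We impose the following conditions.
\begin{itemize}
\item[{\bf A1}] $\log N\asymp\log n$.
\item[{\bf A2}] $k\ge(\log n)^2$ and $\log k=O((\log n)^{1/30})$.
\item[{\bf A3}] $n\lambda^2\le k^2/(8\log n)$.
\end{itemize}

\head{Theorem 1:} \textit{Suppose that {\bf A1}--{\bf A3} hold.
\begin{itemize}
\item[(a)] Under {\bf K1}, every polynomial-time estimator satisfies
\[
\lim_{n\to\infty}\ \sup_{\theta\in\Theta_q(C)}\E L(\widehat\theta,\theta)=2 .
\]
\item[(b)] Under {\bf K2}, for every polynomial-time test of covariance $I$
against $\{I+\lambda\theta\theta^T:\theta\in\Theta_q(C)\}$, the type I error and
the maximal type II error sum to at least $1-o(1)$.
\end{itemize}}

Together with Section \ref{sec:known}, this determines the exponent of the
threshold.

\head{Corollary 1:} \textit{Assume {\bf K1}, {\bf A1}, {\bf A2} and
$\log k/\log\log n\to\infty$. Let $n\lambda^2=k^\nu$ with $\nu$ fixed. If
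$1<\nu<2$, the minimax risk tends to $0$, while the maximum risk of every
polynomial-time estimator tends to $2$. If $\nu>2$, the maximum risk of ASPCA
tends to $0$.}

\vskip.12in
The next theorem uses no hypothesis. Let $m\to\infty$, and suppose that
\begin{equation}\label{eq:range}
k\ge(\log m)^2,\qquad\log k=O((\log m)^{1/30}).
\end{equation}
Set $\kappa=\lceil\max\{\log_2k,(\log m)^{1/30}\}\rceil$. Then
$\log m\asymp\kappa^{30}$, and $\kappa^{30}\le k\le K$ for large $m$.

\head{Theorem 2:} \textit{Under (\ref{eq:range}) there is a randomized map,
computable in time $m^{O(1)}$, from public keys to graphs ${\cal G}$ on $m$
vertices, with the following properties.
\begin{itemize}
\item[(a)] For a genuine public key, there is a random vertex set $S$ such that
the law of $({\cal G},S)$ is close to $\mathrm{PC}(m,k)$. With probability
tending to one, $s$ can be computed in time $m^{O(1)}$ from $S$, the public key
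and the random choices of the map.
\item[(b)] For a scrambled key, the law of ${\cal G}$ is close to $G(m,1/2)$.
\end{itemize}}

\head{Corollary 2:} \textit{Assume (\ref{eq:range}). Under {\bf K1}, every
polynomial-time algorithm finds the planted clique in $\mathrm{PC}(m,k)$ with
probability tending to zero. Under {\bf K2}, every polynomial-time test between
the planted graph and $G(m,1/2)$ has advantage tending to zero.}

\vskip.12in
Indeed, suppose that an algorithm succeeds along a subsequence. Keep one value
of $m$ for each $\kappa$ that occurs, and compose the algorithm with the map.
The resulting circuits have size $m^{O(1)}=2^{O(\kappa^{30})}$ and contradict
the hypothesis.

\section{Reduction scheme}

The scheme uses standard operations: homomorphic evaluation (Gentry, Sahai and
Waters (2013)), flooding (Gentry (2009)), and key switching into a packed
ciphertext (Brakerski and Vaikuntanathan (2011), Brakerski, Gentry and Halevi
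(2013)). Evaluation at the roots $\zeta_i$ is the device of Smart and
Vercauteren (2014). Short decryption hints appear in Brakerski, D\"ottling, Garg
and Malavolta (2020). Our hint differs from theirs in that it decrypts nothing
without a piece of the key. This allows it to be short enough to guess.

\subsection{Computing on the secret key}\label{sec:eval}

For $C_i=AU_i+x_iG$ with $x_i\in\{0,1\}$, we have modulo $Q$
\[
G-C_1\bits(C_2)=-A(U_1\bits(C_2)+x_1U_2)+(1-x_1x_2)G .
\]
This evaluates a NAND gate, and multiplies the bound on the entries of the
matrices $U$ by at most $D+1$. A known bit $x$ is represented by $xG$. Now take
a NAND circuit of depth at most $K^2$ with input $\widehat s$ and output $x$.
Evaluate it on (P2) and keep the last column. The result is
$Aw+x(Q/2)\delta_d$, with $\|w\|_\infty\le(D+1)^{K^2}$.

Put $F=2^K(D+1)^{K^2}$. Add $Aw'$, where $w'$ is uniform on
$\{-F,\ldots,F\}^{2D}$, to obtain
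\begin{equation}\label{eq:real}
v=A(w+w')+x(Q/2)\delta_d .
\end{equation}
For every fixed $w$, the laws of $w+w'$ and $w'$ differ by at most $D2^{-K}$ in
total variation. So, conditionally on the keys and the circuit, $v$ is within
$D2^{-K}$ of
\begin{equation}\label{eq:ideal}
v=Aw'+x(Q/2)\delta_d ,
\end{equation}
which depends on the circuit only through $x$. In both cases $t^Tv$ differs from
$xQ/2$ modulo $Q$ by at most $4DK^4F$. This is $2^{O(\kappa K^2)}$, and so is at
most $Q/K^2$. Write $\|\cdot\|_{\mathbb T}$ for the distance to the nearest
integer. Since $G\,\bits(v)=v$,
\begin{equation}\label{eq:phase}
\|\langle\bits(v),\tau\rangle-x/2\|_{\mathbb T}\le K^{-2}.
\end{equation}

Given such vectors $v_1,\ldots,v_K$ for bits $x_1,\ldots,x_K$, let
$b_u=\bits(v_u)$ and define
\[
a=\sum_{u,j}b_{uj}a_{uj},\qquad y=\sum_{u,j}b_{uj}y_{uj},\qquad
e=\sum_{u,j}b_{uj}e_{uj}.
\]
The pair $E=(a,y)$ is the \textit{packed ciphertext} of $(x_1,\ldots,x_K)$. It
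is computed from public data. The polynomial $e$ is its \textit{hint}, which the
reduction does not know. The sums have $K^8$ terms. Hence $e$ belongs to the set
${\cal H}$ of integer polynomials of degree less than $r$ with coefficients in
$[-H,H]$, where $H=K^{12}$.

\subsection{Local decoding}

The \textit{local key} of row $u$ is
\[
\alpha_u=(\widehat s_{i(u,l)})_{l\le\kappa}\in(\Z_p^c)^\kappa .
\]
For a packed ciphertext $E=(a,y)$ and guesses $\gamma\in(\Z_p^c)^\kappa$ and
$g\in{\cal H}$, put
\[
\xi=\frac1p\Big(y_u-\sum_{l\le\kappa}\beta_{ul}
\big(\langle\widehat a_{i(u,l)},\gamma_l\rangle+\widehat g_{i(u,l)}\big)\Big)
\pmod 1 .
\]
Define $\Dec_u(E,\gamma,g)$ to be $x\in\{0,1\}$ if
$\|\xi-x/2\|_{\mathbb T}\le1/K$, and $\perp$ if there is no such $x$. A local
key and a hint each have $O(\kappa^{29})$ bits, although $E$ carries $2^\kappa$
message bits.

\subsection{Construction of the graph}

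Let $\pi=(kp^{c\kappa}|{\cal H}|)^{-1}$ and $T=k^2/\pi$. Then
\begin{equation}\label{eq:T}
T=2^{O(\kappa^{29})}=m^{o(1)} .
\end{equation}
Each vertex $z=1,\ldots,T$ will receive a \textit{record}
$(u_z,\gamma_z,g_z,E_z)$. The records and $s$ determine the following notions,
recursively in $z$. Let $z_1<\cdots<z_j$ be the marked vertices that precede
$z$.
\begin{itemize}
\item The vertex $z$ is \textit{active} if $u_z=j+1$ and
$\gamma_z=\alpha_{u_z}$.
\item It is \textit{marked} if it is active and
$\Dec_u(E_z,\alpha_u,g_z)\ne\perp$ for all $u\le K$.
\end{itemize}
Perform steps $1^o$--$3^o$ for $z=1,\ldots,T$ in turn, and then steps $4^o$ and
$5^o$.

\begin{itemize}
\item[$1^o$] Draw $u_z\in\{1,\ldots,k\}$, $\gamma_z\in(\Z_p^c)^\kappa$ and
$g_z\in{\cal H}$ uniformly. Draw a fair bit $\rho(z',z)$ for each $z'<z$.

\item[$2^o$] Write down a circuit with input $\widehat s$ and outputs
\[
x_u=\begin{cases}\rho(z_u,z)&\mbox{if $z$ is active and $u\le j$,}\\
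0&\mbox{otherwise,}\end{cases}\qquad u=1,\ldots,K.
\]
The earlier records, $u_z$, $\gamma_z$ and the bits $\rho(\cdot,z)$ are built in
as constants.

\item[$3^o$] Evaluate the circuit as in Section \ref{sec:eval}, with a fresh
$w'$ for each output. Let $E_z$ be the packed ciphertext.

\item[$4^o$] For each pair $z'<z$, compute
$\Dec_{u_{z'}}(E_z,\gamma_{z'},g_z)$. If it is $\perp$, decide the edge
$\{z',z\}$ by a fresh fair coin. Otherwise include the edge if and only if the
decoded bit equals $\rho(z',z)$.

\item[$5^o$] Map the $T$ vertices into $\{1,\ldots,m\}$ by a uniform injection
$\iota$. Decide all remaining edges by fair coins. The result is ${\cal G}$.
\end{itemize}

We check that the circuit in $2^o$ can be taken to have depth at most $K^2$. For
all $z'<z$ in parallel, it tests whether $\gamma_{z'}=\alpha_{u_{z'}}$ and
$\Dec_u(E_{z'},\alpha_u,g_{z'})\ne\perp$ for all $u\le K$. Each decoder has size
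$\kappa^{O(1)}$, so this takes depth $\kappa^{O(1)}$. The vertex $z_i$ is the
first $z'>z_{i-1}$ with $u_{z'}=i$ that passes the test. Its indicator vector is
computed from that of $z_{i-1}$ by prefix disjunctions, in depth $O(\log T)$.
Selecting the outputs takes a further depth $\kappa^{O(1)}$. The total is
$k\kappa^{O(1)}\le K^2$ for large $\kappa$. The size is $T^{O(1)}$, so the whole
scheme runs in time $m^{O(1)}$.

\section{Proof of Theorem 2}

The proof shows that the marked vertices form a clique, and that any other
vertex has only a few edges that are not fair coins. Step $5^o$ makes these few
edges statistically invisible.

\subsection{Correct and incorrect hints}

Put $\ell=r\kappa=O(\kappa^{29})$.

\head{Lemma 1:} \textit{With probability tending to one, (P1) has the following
properties.
\begin{itemize}
\item[(i)] For every nonzero $\Delta\in{\cal H}-{\cal H}$, there are at most
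$\ell$ rows $u$ for which $(B\widehat\Delta)_u/p$ is within $2/K$ of $\{0,1/2\}$
modulo $1$.
\item[(ii)] Every $i\le r$ equals $i(u,l)$ for some $u\le k$ and $l\le\kappa$.
\end{itemize}}

\noindent{\bf Proof :} Fix $\Delta$. Multiplication by $\Delta$ on
$\Z[X]/(X^r+1)$ is an $r\times r$ integer matrix with entries bounded by $2H$.
Its determinant is at most $(2Hr)^r$ in absolute value. It is nonzero, because
$X^r+1$ is irreducible over $\mathbb{Q}$. Let $r_0$ be the number of zero
entries of $\widehat\Delta$. Modulo $p$ the matrix has corank $r_0$, so
$p^{r_0}$ divides its determinant. Hence
\[
r_0\le r\log(2Hr)/\log p\le r/2 .
\]
The $\kappa$ indices of a given row therefore all miss the support of
$\widehat\Delta$ with probability at most $2^{-\kappa}=1/K$. If they do not,
$(B\widehat\Delta)_u$ is conditionally uniform on $\Z_p$. So the row satisfies
the condition in (i) with probability at most $1/K+8/K+2/p\le10/K$.

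The rows are independent. Thus $\ell$ or more of them satisfy the condition with
probability at most $\binom K\ell(10/K)^\ell\le10^\ell/\ell!$. There are at most
$(4H+1)^r\le2^{13\ell}$ choices of $\Delta$, and
$2^{13\ell}10^\ell/\ell!\to0$. This proves (i). Property (ii) fails with
probability at most $r\exp(-k\kappa/r)$, which tends to zero because
$k\ge\kappa^{30}$. \hfill$\Box$

\head{Lemma 2:} \textit{Suppose that (i) holds. Let $E$ be a packed ciphertext
of $(x_u)$ with hint $e$, formed from vectors of the form (\ref{eq:real}) or
(\ref{eq:ideal}). Then $\Dec_u(E,\alpha_u,e)=x_u$ for all $u$. If
$g\in{\cal H}$ and $g\ne e$, then $\Dec_u(E,\alpha_u,g)=\perp$ for all but at
most $\ell$ values of $u$.}

\vskip.1in\noindent{\bf Proof :} Sum (\ref{eq:switch}) with weights $b_{uj}$.
This gives $y=B\widehat\sigma+\omega$, where $\sigma=a\cdot s+e$ and
\[
\omega_u=\sum_jb_{uj}\lfloor p\tau_j\rfloor+\sum_{u',j}b_{u'j}(f_{u'j})_u .
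\]
By (\ref{eq:phase}),
\[
\|\omega_u/p-x_u/2\|_{\mathbb T}\le K^{-2}+D/p+K^8/K^{10}\le1/K .
\]
When $\gamma=\alpha_u$, the decoder computes
$\xi=\omega_u/p+(B\widehat\Delta)_u/p$ with $\Delta=e-g$. If $\Delta=0$, it
returns $x_u$. If $\Delta\ne0$ and it returns a bit, then
$(B\widehat\Delta)_u/p$ is within $2/K$ of $\{0,1/2\}$, and (i) applies.
\hfill$\Box$

\subsection{The ideal process}

Define the \textit{ideal process} by using (\ref{eq:ideal}) in place of
(\ref{eq:real}) throughout step $3^o$. Couple the two processes one evaluation
at a time. They coincide, together with the keys, the guesses and the bits
$\rho$, except with probability at most $TKD2^{-K}$. This tends to zero by
(\ref{eq:T}). It is therefore enough to study the ideal process.

Call $\rho(z',z)$ \textit{consulted} if $z'$ is marked and $z$ is active. In the
ideal process, $E_z$ depends on $\rho(\cdot,z)$ only through the consulted bits.
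Which bits are consulted is determined by the keys, the earlier records and
$(u_z,\gamma_z)$. Later records depend on $\rho(\cdot,z)$ only through $E_z$. So
we may postpone drawing the unconsulted bits until step $4^o$.

Let ${\cal F}$ be generated by all the randomness of the keys, the records with
their hints, and the consulted bits. We have shown the following.
\begin{itemize}
\item[(*)] Given ${\cal F}$, the edges made in $4^o$ are independent. The edge
$\{z',z\}$, with $z'<z$, is a fair coin unless $z'$ is marked, $z$ is active and
$\Dec_{u_{z'}}(E_z,\gamma_{z'},g_z)\ne\perp$. In that case it is determined by
${\cal F}$.
\end{itemize}

\subsection{Proof of Part (a)}

Condition on keys for which the conclusions of Lemma 1 hold. Since $\ell<K$,
Lemma 2 shows that an active vertex $z$ is marked if and only if $g_z$ is the
hint of $E_z$. The guess $g_z$ plays no part in forming $E_z$. So, as long as
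fewer than $k$ vertices are marked, each new vertex is marked with conditional
probability exactly $\pi$. The expected number of vertices needed for $k$ marks
is $k/\pi=T/k$. By Markov's inequality, $k$ vertices are marked with probability
at least $1-1/k$. No further vertex can be active, since $u_z\le k$.

Work on this event, and let $S=\{\iota(z_1),\ldots,\iota(z_k)\}$. Off the events
considered, let $S$ be arbitrary. Given ${\cal F}$, the set $S$ is uniform.

The marked vertex $z_u$ has index $u_{z_u}=u$ and guess
$\gamma_{z_u}=\alpha_u$. Consider an active vertex $z$.
\begin{itemize}
\item If $z$ is marked, then $g_z$ is its hint. For each $z_u<z$, Lemma 2 gives
$\Dec_u(E_z,\alpha_u,g_z)=x_u=\rho(z_u,z)$. The edge $\{z_u,z\}$ is present.
\item If $z$ is not marked, then $g_z$ is not its hint. By Lemma 2 and (*), at
most $\ell$ of its edges to marked vertices are determined by ${\cal F}$.
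\end{itemize}

Now condition on ${\cal F}$ and on $\iota(z_1),\ldots,\iota(z_k)$. All edges
inside $S$ are present. The edges with both ends outside $S$ are independent
fair coins, and are independent of the rest of the graph. It remains to consider
the $m-k$ vectors in $\{0,1\}^S$ that list the edges from each outside vertex to
$S$.

Of these, $T-k$ come from unmarked vertices of the construction. Each has a law
that is specified by the conditioning and has density at most $2^\ell$ with
respect to the uniform law. They occupy uniformly random distinct positions. The
other vectors are uniform, and all are independent given the positions. By Lemma
3 of the Appendix, the $\chi^2$ divergence of their joint law from the uniform
law is at most
\[
\exp\Big(\frac{T^22^\ell}{m-k}\Big)-1 .
\]
This tends to zero, since $T^22^\ell=2^{O(\kappa^{29})}$ and
$\log m\asymp\kappa^{30}$. The bound does not depend on the conditioning. Hence
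the law of $({\cal G},S)$ is close to $\mathrm{PC}(m,k)$.

Finally, the records of the vertices in $\iota^{-1}(S)$ contain
$\alpha_1,\ldots,\alpha_k$. By Lemma 1(ii) these contain every $\widehat s_i$,
and interpolation gives $s$.

\subsection{Proof of Part (b)}

Scrambling does not alter (P2), so the comparison with the ideal process and
property (*) remain valid. If no vertex is marked, (*) shows that all edges are
independent fair coins. It suffices to show that this event has probability
tending to one.

Up to and including the first marked vertex, all outputs $x_u$ are zero. We may
therefore consider the process in which they are always zero. In that process
the vectors $b_u=\bits(Aw')$ are independent of the $y_{uj}$. Fix $z$. If some
$b_u$ is nonzero, the component $y$ of $E_z$ is uniform on $\Z_p^K$, given all
the randomness other than the $y_{uj}$. Then $\Dec_u(E_z,\alpha_u,g_z)\ne\perp$
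for all $u$ with probability at most $(5/K)^K$.

If $A\ne0$, then $Aw'=0$ with probability at most $2/3$. To see this, fix all
entries of $w'$ except one that multiplies a nonzero column; two consecutive
values of this entry cannot both give zero. So all the $b_u$ vanish with
probability at most $(2/3)^K$. The probability that some vertex is marked is
thus at most
\[
\mathbb{P}(A=0)+T\{(2/3)^K+(5/K)^K\}\to0 .
\]

\section{Proof of Theorem 1}

We pass from a graph to Gaussian observations and apply Corollary 2. The method
is known. The Gaussianization is due to Ma and Wu (2015) and Brennan, Bresler
and Huleihel (2018). Brennan and Bresler (2019) used a Wishart approximation to
get tight bounds from small cliques. We give the details because our range of
parameters is different.

Put $m=\lfloor\min\{N^{1/3},n^{1/12}\}\rfloor$ and $N_1=m^3$. By {\bf A1} and
{\bf A2}, $\log m\asymp\log n$ and (\ref{eq:range}) holds. Put
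$\mu=\lambda\sqrt n/k$, so that $\mu^2\le1/(8\log n)$ by {\bf A3}. Let $Z$
denote a symmetric $N_1\times N_1$ matrix with independent entries, $N(0,1)$
above the diagonal and $N(0,2)$ on it. Start from
$({\cal G},S)\sim\mathrm{PC}(m,k)$.

\subsection{From the graph to a Gaussian matrix}

Let $\phi_\mu$ be the $N(\mu,1)$ density, and let
$\epsilon=\int(\phi_\mu-2\phi_0)_+$. The integrand vanishes to the left of
$\mu^{-1}\log2+\mu/2$. So for large $n$,
\[
\epsilon\le\mathbb{P}\big(N(0,1)>1/(2\mu)\big)\le e^{-1/(8\mu^2)}\le1/n .
\]
Replace each edge of ${\cal G}$ by a draw from $\phi_\mu$. Replace each non-edge
by a draw from $(2\phi_0-\phi_\mu)_+/(1+\epsilon)$, obtained by rejection
sampling from $\phi_0$. A fair coin then becomes a variable within $\epsilon$ of
$N(0,1)$ in total variation. The total error is at most $m^2/n\to0$.

Fill the $m$ diagonal entries with independent $N(\mu,2)$ variables. Enlarge the
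matrix to order $N_1$, with new entries distributed as in $Z$. Permute the
indices at random, and call the result $Y$. We continue to write $S$ for the
image of the clique, and set $\theta=k^{-1/2}\mathbf{1}_S$.

Given $S$, there are $m-k$ shifted diagonal entries outside $S$, at uniformly
random positions among $N_1-k$. The likelihood ratio of each has second moment
$e^{\mu^2/2}\le2$. Since $m^2/N_1\to0$, Lemma 3 allows us to remove these
shifts. Hence, given $S$, the law of $Y$ is close to that of
\[
\mu\mathbf{1}_S\mathbf{1}_S^T+Z=\lambda\sqrt n\,\theta\theta^T+Z .
\]

\subsection{From the matrix to the observations}

Let $\Sigma=I+\lambda\theta\theta^T$ and $W=nI+\sqrt n\,Y$. The law of $W$ is
close to that of $n\Sigma+\sqrt n\,Z$. We use the theorem of Jiang and Li (2015)
and Bubeck, Ding, Eldan and R\'acz (2016): \textit{if $N_1^3/n\to0$, the Wishart
law with $n$ degrees of freedom and covariance $I_{N_1}$ is close to the law of
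$nI+\sqrt n\,Z$.} Here $N_1^3\le n^{3/4}$. It follows that the Wishart law with
covariance $\Sigma$ is close to the law of
$n\Sigma+\sqrt n\,\Sigma^{1/2}Z\Sigma^{1/2}$.

Use an orthonormal basis that contains $\theta$. In it,
$\Sigma^{1/2}Z\Sigma^{1/2}$ differs from $Z$ only in that $N_1$ independent
entries have their variances multiplied by $1+O(\lambda)$. The Kullback--Leibler
divergence is $O(N_1\lambda^2)=O(k^2n^{-3/4})\to0$. Thus the law of $W$ is close
to the Wishart law with covariance $\Sigma$.

If $W$ is positive definite, form $W^{1/2}O$, where $O$ is a uniform
$N_1\times n$ matrix with orthonormal rows. Otherwise use the zero matrix. When
$W$ is exactly Wishart, rotation invariance shows that $W^{1/2}O$ has
independent $N(0,\Sigma)$ columns. Append $N-N_1$ rows of independent standard
normal entries, and pad $\theta$ with zeros. Given $S$, the law of the result is
close to that of $(X_1,\ldots,X_n)$ with parameter $\theta\in\Theta_q(C)$.

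All these steps can be carried out in polynomial time to polynomially many
digits, except on an event of vanishing probability. The entries of the target
have bounded densities. So with enough digits, the rounded data are unaffected
with probability tending to one.

If ${\cal G}\sim G(m,1/2)$, the same argument with $S$ empty produces data whose
law is close to that of a sample from $N(0,I_N)$. Part (b) now follows from
Corollary 2.

\subsection{Completion of the proof of Theorem 1}

Suppose that an estimator has maximum risk at most $2-4\varepsilon$ along a
subsequence, for a fixed $\varepsilon>0$. Then
$\E|\langle\widehat\theta,\theta\rangle|\ge2\varepsilon$ for every $\theta$. On
the data just constructed, $|\langle\widehat\theta,\theta\rangle|\ge\varepsilon$
with probability at least $\varepsilon-o(1)$.

Let $J$ be the set of vertices $i$ of ${\cal G}$ with
$|\widehat\theta_i|\ge\varepsilon/(2\sqrt k)$. Then $|J|\le4k/\varepsilon^2$.
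The coordinates in $S\setminus J$ contribute at most $\varepsilon/2$ to the
inner product. Those in $S\cap J$ contribute at most $(|S\cap J|/k)^{1/2}$. So
on the above event, $|S\cap J|\ge\varepsilon^2k/4$.

Let $h=\lceil3\log_2m\rceil$, so that $h=o(k)$. A uniform $h$-subset of $J$ lies
in $S$ with probability at least $(\varepsilon^4/32)^h=m^{-O(1)}$. Try
polynomially many subsets, and apply the procedure of Lemma 4 to each. Output
any $k$-clique that is found. This recovers $S$ in polynomial time with
probability at least $\varepsilon-o(1)$, contradicting Corollary 2.

\section{Appendix}

\subsection{Hiding a few coordinates among many}

\head{Lemma 3:} \textit{Let $P$ be a probability measure, and let
$\varphi_1,\ldots,\varphi_T$ be densities with respect to $P$ such that
$\int\varphi_i^2\,dP\le b$. Choose a uniform injection
$\iota:\{1,\ldots,T\}\to\{1,\ldots,M\}$. Given $\iota$, draw $M$ independent
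coordinates, with density $\varphi_i$ at position $\iota(i)$ and law $P$
elsewhere. Then the $\chi^2$ divergence of the resulting law from
$P^{\otimes M}$ is at most $\exp(T^2b/M)-1$.}

\vskip.1in\noindent{\bf Proof :} Let $\iota'$ be an independent copy of $\iota$,
and let $V$ be the intersection of their images. In the second moment of the
likelihood ratio, a position outside $V$ contributes a factor $1$. By the
Cauchy--Schwarz inequality, a position in $V$ contributes at most $b$. The
second moment is therefore at most
\[
\E b^{|V|}=\E\sum_{V'\subset V}(b-1)^{|V'|}
\le\sum_{j=0}^T\binom Tj\Big(\frac{bT}{M}\Big)^j\le\exp(T^2b/M).
\]
Here we used $b\ge1$, and that the image of $\iota'$ contains a given $j$-set
with probability at most $(T/M)^j$. \hfill$\Box$

\subsection{Completing a clique}

\head{Lemma 4:} \textit{Assume (\ref{eq:range}), and let
$h=\lceil3\log_2m\rceil$. The following holds with probability tending to one
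under $\mathrm{PC}(m,k)$. The set $S$ is the only $k$-clique. For any $h$-subset
$V$ of $S$, let $\Gamma$ consist of $V$ and its common neighbors. Then $S$ is
the set of vertices of $\Gamma$ with at least $k-1$ neighbors in $\Gamma$.}

\vskip.1in\noindent{\bf Proof :} Exclude the following three events. First, some
vertex outside $S$ has more than $2k/3$ neighbors in $S$. Second, some
$h$-subset of $S$ is completely joined to $h$ outside vertices. Third, $h$
outside vertices form a clique. Their probabilities are at most $me^{-k/18}$,
$m^{2h}2^{-h^2}$ and $m^h2^{-h(h-1)/2}$, which all tend to zero.

A $k$-clique other than $S$ would now have at least $k/3\ge h$ outside vertices,
which is impossible. The set $\Gamma$ contains $S$ and fewer than $h$ other
vertices. Each of the latter has at most $2k/3+h<k-1$ neighbors in $\Gamma$.
\hfill$\Box$

\subsection{Proof of Proposition 1}

With the cycle cut, $s$ enters the public key only through the $\sigma_{uj}$. By
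{\bf E1}, these may be replaced with independent uniform elements of $R$. Apply
{\bf E2} to the $K^8$ pairs $(u,j)$ one at a time. This replaces the vectors
$B\widehat\sigma_{uj}+f_{uj}$, and hence the $y_{uj}$, with independent uniform
vectors. Now $t$ enters only through $A$, which may be replaced with a uniform
matrix by {\bf E3}.

For uniform $A$, the map $w\mapsto Aw$ from $\{0,1\}^{2D}$ to $\Z_Q^d$ is a
universal hash function, since the difference of two distinct inputs has an
entry $\pm1$. Its range has $2^D$ elements. By the leftover hash lemma, each
column of each $AU$ is, jointly with $A$, within $2^{-D/2}$ of uniform. There
are $K^{O(1)}$ such columns, independent given $A$. The total advantage over all
the replacements is $K^{-\omega(1)}$. \hfill$\Box$

\section*{Reference}

\begin{enumerate}
\item Abram, D., Beimel, A., Ishai, Y., Kushilevitz, E. and Narayanan, V.
(2023) : Cryptography from planted graphs: security with logarithmic-size
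messages, \textit{TCC}.
\item Albrecht, M. R., Player, R. and Scott, S. (2015) : On the concrete
hardness of learning with errors, \textit{Journal of Mathematical Cryptology},
{\bf 9}.
\item Berthet, Q. and Rigollet, P. (2013) : Complexity theoretic lower bounds
for sparse principal component detection, \textit{COLT}.
\item Brakerski, Z., D\"ottling, N., Garg, S. and Malavolta, G. (2020) :
Candidate iO from homomorphic encryption schemes, \textit{Eurocrypt}.
\item Brakerski, Z., Gentry, C. and Halevi, S. (2013) : Packed ciphertexts in
LWE-based homomorphic encryption, \textit{PKC}.
\item Brakerski, Z. and Vaikuntanathan, V. (2011) : Efficient fully homomorphic
encryption from (standard) LWE, \textit{FOCS}.
\item Brennan, M. and Bresler, G. (2019) : Optimal average-case reductions to
sparse PCA: from weak assumptions to strong hardness, \textit{COLT}.
\item Brennan, M., Bresler, G. and Huleihel, W. (2018) : Reducibility and
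computational lower bounds for problems with planted sparse structure,
\textit{COLT}.
\item Bresler, G. and Harbuzova, A. (2025) : Computational equivalence of spiked
covariance and spiked Wigner models via Gram--Schmidt perturbation,
\textit{COLT}.
\item Bruna, J., Regev, O., Song, M. J. and Tang, Y. (2021) : Continuous LWE,
\textit{STOC}.
\item Bubeck, S., Ding, J., Eldan, R. and R\'acz, M. Z. (2016) : Testing for
high-dimensional geometry in random graphs, \textit{Random Structures and
Algorithms}, {\bf 49}.
\item Cai, T. T., Ma, Z. and Wu, Y. (2013) : Sparse PCA: optimal rates and
adaptive estimation, \textit{Annals of Statistics}, {\bf 41}.
\item Deshpande, Y. and Montanari, A. (2016) : Sparse PCA via covariance
thresholding, \textit{Journal of Machine Learning Research}, {\bf 17}.
\item Ding, Y., Kunisky, D., Wein, A. S. and Bandeira, A. S. (2024) :
Subexponential-time algorithms for sparse PCA, \textit{Foundations of
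Computational Mathematics}, {\bf 24}.
\item Ducas, L. and Micciancio, D. (2015) : FHEW: bootstrapping homomorphic
encryption in less than a second, \textit{Eurocrypt}.
\item Fu, D., Jones, C., Sohn, Y. and Wein, A. S. (2026) : Degree-$o(n)$
optimality of approximate message passing, arXiv:2611.35830.
\item Gao, C., Ma, Z. and Zhou, H. H. (2017) : Sparse CCA: adaptive estimation
and computational barriers, \textit{Annals of Statistics}, {\bf 45}.
\item Gentry, C. (2009) : A fully homomorphic encryption scheme,
\textit{Ph. D. Thesis}, Stanford University.
\item Gentry, C., Sahai, A. and Waters, B. (2013) : Homomorphic encryption from
learning with errors: conceptually-simpler, asymptotically-faster,
attribute-based, \textit{Crypto}.
\item Ghosal, R., Hair, I. M., Jain, A. and Sahai, A. (2026) : Using the planted
clique conjecture for cryptography: public-key encryption from planted clique
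and noisy $k$-LIN over expanders, arXiv:2611.11701.
\item Gupte, A., Vafa, N. and Vaikuntanathan, V. (2022) : Continuous LWE is as
hard as LWE and applications to learning Gaussian mixtures, \textit{FOCS}.
\item Jain, A., Lin, H. and Saha, S. (2024) : A systematic study of sparse LWE,
\textit{Crypto}.
\item Jiang, T. and Li, D. (2015) : Approximation of rectangular beta-Laguerre
ensembles and large deviations, \textit{Journal of Theoretical Probability},
{\bf 28}.
\item Johnstone, I. M. and Lu, A. Y. (2009) : On consistency and sparsity for
principal components analysis in high dimensions, \textit{Journal of the
American Statistical Association}, {\bf 104}.
\item Juels, A. and Peinado, M. (2000) : Hiding cliques for cryptographic
security, \textit{Designs, Codes and Cryptography}, {\bf 20}.
\item Koppula, V. and Waters, B. (2016) : Circular security separations for
arbitrary length cycles from LWE, \textit{Crypto}.
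\item Langlois, A. and Stehl\'e, D. (2015) : Worst-case to average-case
reductions for module lattices, \textit{Designs, Codes and Cryptography},
{\bf 75}.
\item Ma, Z. and Wu, Y. (2015) : Computational barriers in minimax submatrix
detection, \textit{Annals of Statistics}, {\bf 43}.
\item Paul, D. and Johnstone, I. M. (2012) : Augmented sparse principal
component analysis for high dimensional data, arXiv preprint (manuscript of
2007).
\item Regev, O. (2009) : On lattices, learning with errors, random linear codes,
and cryptography, \textit{Journal of the ACM}, {\bf 56}.
\item Smart, N. P. and Vercauteren, F. (2014) : Fully homomorphic SIMD
operations, \textit{Designs, Codes and Cryptography}, {\bf 71}.
\item Vu, V. Q. and Lei, J. (2013) : Minimax sparse principal subspace
estimation in high dimensions, \textit{Annals of Statistics}, {\bf 41}.
\item Wang, T., Berthet, Q. and Samworth, R. J. (2016) : Statistical and
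computational trade-offs in estimation of sparse principal components,
\textit{Annals of Statistics}, {\bf 44}.
\end{enumerate}

\end{document}
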